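\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{teo}{Theorem}
\renewcommand{\theteo}{\Alph{teo}}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\jap}[1]{\langle #1\rangle}

\title{Convex spheres with prescribed geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every reversible Reeb flow close to the geodesic flow of a positively curved Riemannian two-sphere is smoothly conjugate to the geodesic flow of a nearby Riemannian metric. Without reversibility, the same holds with a Randers metric. The main tool is a method that uses conjugate points to write any function on the unit tangent bundle as the sum of a coboundary and a function that is affine on each fibre, with tame estimates. As an application, we show that there are strictly convex surfaces whose geodesic flow has positive metric entropy. Such metrics are $C^2$-dense among positively curved two-spheres, and they exist arbitrarily $C^\infty$-close to the round metric in every dimension. We also obtain ergodic magnetic flows close to the round geodesic flow. Finally, we characterize the Zoll metrics, among positively curved spheres, as the local maxima of the normalized Birkhoff invariant.
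\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Riemannian two-sphere is called Zoll when its geodesics are simple, closed and of equal length. Guillemin \cite{Gui} showed that the round metric has Zoll deformations in the direction of every odd function. Up to scale, all Zoll spheres have the same geodesic flow, in the sense of smooth conjugacy (see \cite{ABHS1}, Theorem B.1). Some basic invariants of a positively curved sphere $(\Sph^2,g)$ depend only on this flow. One is the area. Another is the Birkhoff min-max invariant $w_B(\Sph^2,g)$, which in positive curvature is the length of a shortest closed geodesic, by a theorem of Calabi and Cao \cite{CC}.

Ambrozio, Miranda and Montezuma \cite{AMM} compared $w_B$ with min-max widths built from the distance function. They proved that these widths, unlike $w_B$ and the area, single out the round metric among Zoll spheres. Their results concern the part of the geometry that the geodesic flow does not see. Here we study the complementary question: which flows are geodesic flows of convex spheres?

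Let $\pi:Y\to\Sph^2$ be the unit tangent bundle of $g$, and let $\alpha$ be the Liouville form, $\alpha_y=g(y,d\pi\,\cdot)$. The geodesic flow is the Reeb flow of $\alpha$. The involution $\iota(y)=-y$ satisfies $\iota^*\alpha=-\alpha$, and we call any one-form with this symmetry \emph{reversible}. Given a function $u$ and a small one-form $\theta$ on $\Sph^2$, radial projection in the tangent planes identifies the Reeb flow of $e^u\alpha$ with the geodesic flow of $e^{2u}g$. It identifies the Reeb flow of $e^u\alpha+\pi^*\theta$ with the geodesic flow of the Randers metric $e^u|\cdot|_g+\theta$. All objects in this paper are of class $C^\infty$ unless stated otherwise.

We work under the assumption that
\begin{equation}\tag{$\star$}\label{star}
\textit{every geodesic $\gamma:\R\to(\Sph^2,g)$ has a pair of conjugate points.}
\end{equation}
Spheres of positive curvature and Zoll spheres satisfy \eqref{star}. Our main result says that, near such a metric, reversibility is the only restriction that Riemannian geometry imposes on a Reeb flow.

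\begin{teo}\label{thmA}
Let $(\Sph^2,g)$ satisfy \eqref{star}. There are $r\in\mathbb N$ and $\varepsilon>0$ with the following property. For every one-form $\beta$ on $Y$ with $\|\beta-\alpha\|_{C^r}<\varepsilon$, there exist a function $u$ and a one-form $\theta$ on $\Sph^2$, and a diffeomorphism $\Psi$ of $Y$, such that
\[
\Psi^*\beta=e^u\alpha+\pi^*\theta .
\]
If $\beta$ is reversible, then one can take $\theta=0$ and $\Psi$ commuting with $\iota$, so that the Reeb flow of $\beta$ is smoothly conjugate to the geodesic flow of the Riemannian metric $e^{2u}g$. In both cases, $(u,\theta,\Psi)\to(0,0,\mathrm{id})$ in $C^\infty$ as $\beta\to\alpha$ in $C^\infty$.
\end{teo}

In particular, the geodesic flow of every reversible Finsler metric close to $g$ is conjugate to a Riemannian one, by a map that preserves time and volume. No integrability, non-degeneracy or arithmetic condition is required.

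A well-known obstacle in the study of geodesic flows is that a change of metric affects whole fibres of $Y$, so that perturbations localized in phase space are not Riemannian (see, for instance, \cite{Rif} and \cite{CG}). The classical substitutes prescribe a finite jet of a Poincar\'e map along an orbit, as in the work of Klingenberg and Takens \cite{KT} and of Contreras and Paternain \cite{CP}. Theorem \ref{thmA} removes the obstacle on convex spheres, because it prescribes the entire flow.

Our first application concerns the \emph{metric entropy} of the geodesic flow, that is, its entropy with respect to the Liouville measure. By Pesin's formula \cite{Pes}, it is positive exactly when a set of geodesics of positive measure has a positive Lyapunov exponent. Donnay \cite{Don} and Burns and Gerber \cite{BG} constructed two-spheres with positive metric entropy, using regions of negative curvature. (See also the recent work \cite{BGR}.) In positive curvature, Knieper and Weiss \cite{KW} obtained positive \emph{topological} entropy, which can be carried by a set of measure zero. To our knowledge, it has remained open whether a positively curved Riemannian metric can have positive metric entropy (see \cite{BM} for this circle of problems). Finsler and Hamiltonian examples close to integrable systems were found by Burago and Ivanov \cite{BI} and by Burago, Chen and Ivanov \cite{BCI}. Combining Theorem \ref{thmA} with the solution of Herman's positive entropy conjecture by Berger and Turaev \cite{BT}, we prove:

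\begin{teo}\label{thmB}
Let $(\Sph^2,g)$ satisfy \eqref{star} and have a closed geodesic that is not hyperbolic. Then $g$ is a $C^\infty$-limit of conformal metrics whose geodesic flows have positive metric entropy. Moreover, the metrics with positive metric entropy are $C^2$-dense among all positively curved metrics on $\Sph^2$.
\end{teo}

The first assertion applies to every Zoll sphere and to every positively curved sphere of revolution. By the solution of the Weyl problem \cite{Nir}, the positively curved examples are smooth strictly convex surfaces in $\R^3$. A warped product construction then gives examples in all dimensions.

\begin{teo}\label{thmC}
For every $n\geq2$, the round metric on $\Sph^n$ is a $C^\infty$-limit of Riemannian metrics whose geodesic flows have positive metric entropy.
\end{teo}

Thus, no pinching of the sectional curvature short of constancy forces the metric entropy to vanish.

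We do not know whether a convex sphere can have an ergodic geodesic flow. Katok \cite{Kat} constructed ergodic Finsler metrics close to the round one, but they are not reversible. Theorem \ref{thmA} shows that their dynamics can be produced by an arbitrarily weak magnetic field.

\begin{teo}\label{thmD}
There are metrics $g_m$ and one-forms $\theta_m$ on $\Sph^2$, converging in $C^\infty$ to the round metric and to zero, such that the geodesic flow of the Randers metric $|\cdot|_{g_m}+\theta_m$ is ergodic. Equivalently, the unit speed magnetic flow of $(g_m,d\theta_m)$ is ergodic.
\end{teo}

Our last result returns to the Birkhoff invariant. \'Alvarez Paiva and Balacheff \cite{APB} proved that a contact form that locally maximizes the systolic ratio has a periodic Reeb flow. Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{ABHS2} proved that Zoll spheres are local maxima. The argument of \cite{APB} uses perturbations in phase space, so it does not apply directly to a metric that is only known to be a maximum among Riemannian metrics. Theorem \ref{thmA} makes it applicable.

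\begin{teo}\label{thmE}
A positively curved metric on $\Sph^2$ is a local maximum of $w_B^2/\mathrm{area}$ among Riemannian metrics, in the $C^\infty$ topology, if and only if it is Zoll.
\end{teo}

All these results rest on a linear statement, Theorem \ref{thm-linear}: every function on $Y$ is a derivative along the flow plus a function whose Fourier modes along the fibres have degree at most one in absolute value. For reversible Finsler perturbations of the round sphere, this amounts to the invertibility of the Funk transform on even functions. For nearby metrics the geodesics need not close, and the proof must not depend on their long-time behaviour.

Since the functions are real, it suffices to eliminate the modes of positive degree. Finitely many of them can be eliminated because the sphere has no holomorphic differentials. The rest is decomposed into waves, and each wave is moved along the flow for a bounded time. Its frequency along the fibres obeys the Jacobi equation, so by \eqref{star} it can be made negative. What remains of positive degree is small and smooth. Theorem \ref{thmA} then follows by a Nash--Moser iteration.

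The Fourier analysis on $Y$ is that of Guillemin and Kazhdan \cite{GK}. The change of sign at conjugate points has been used in the microlocal study of ray transforms by Monard, Stefanov and Uhlmann \cite{MSU}, and in that of fibrewise holomorphic invariant distributions by Bohr, Lefeuvre and Paternain \cite{BLP}. The use of the Nash--Moser method to construct metrics with prescribed geodesic behaviour goes back to \cite{Gui}; see \cite{AMN} for minimal hypersurfaces.

Section \ref{sec-prelim} fixes notation and lists the standard estimates that we use. Section \ref{sec-linear} solves the linearized problem, and Section \ref{sec-newton} proves Theorems \ref{thmA} and \ref{thmD}. Theorems \ref{thmB} and \ref{thmC} are proved in Section \ref{sec-entropy}, and Theorem \ref{thmE} in Section \ref{sec-zoll}.

\section{Definitions and preliminary results}\label{sec-prelim}

Until the end of Section \ref{sec-newton}, $g$ is a fixed metric satisfying \eqref{star}, with Gaussian curvature $K$. Constants may depend on $g$. Functions on $\Sph^2$ are regarded as functions on $Y$.

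\subsection{The unit tangent bundle}

We refer to \cite{GK} and \cite{PSU} for the facts in the next two paragraphs. Let $X$ be the geodesic vector field, $V$ the generator of the rotation of the fibres, and $H=[V,X]$. Then
\begin{equation}\label{eq-structure}
[V,X]=H,\qquad [V,H]=-X,\qquad [X,H]=KV.
\end{equation}
The coframe dual to $(X,H,V)$ is $(\alpha,\alpha^\perp,\omega)$. We have $d\alpha=\omega\wedge\alpha^\perp$, and $\alpha\wedge\alpha^\perp$ is the pull-back of the area form $dA$.

Let $\Omega_k=\{f\in C^\infty(Y,\mathbb C):Vf=ikf\}$ be the space of functions of \emph{degree} $k$, and let $\Pi_k$ be the corresponding orthogonal projection of $L^2(Y)$. The real functions in $\Omega_{-1}\oplus\Omega_0\oplus\Omega_1$ are those of the form $y\mapsto v(\pi y)+\vartheta(y)$, with $v$ a function and $\vartheta$ a one-form on $\Sph^2$. The operators $\eta_\pm=\frac12(X\mp iH)$ map $\Omega_k$ to $\Omega_{k\pm1}$. They are elliptic operators between line bundles over $\Sph^2$, and $\eta_+^*=-\eta_-$. For $k\geq1$, the kernel of $\eta_-$ in $\Omega_k$ is the space of holomorphic $k$-differentials, which is zero on the sphere.

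Hence, for every $k\geq0$, the operator $\eta_+:\Omega_k\to\Omega_{k+1}$ has the right inverse
\[
G_k=\eta_-(\eta_+\eta_-)^{-1}:\Omega_{k+1}\to\Omega_k .
\]
It has order $-1$, and so it is bounded in every $C^s$ norm. This is the only place in the proof of Theorem \ref{thmA} where we use the topology of the surface. We also write
\[
\Pi_+=\sum_{k\geq1}\Pi_k,\qquad \Pi_{>N}=\sum_{k>N}\Pi_k .
\]

For a pair $a=(u,\theta)$, consisting of a real function and a real one-form on $\Sph^2$, put
\[
\alpha_a=e^u\alpha+\pi^*\theta .
\]
This is a contact form if $a$ is $C^1$-small. Writing $d\theta=m_\theta\,dA$, we find
\[
d\alpha_a=e^u\big(\omega-(Hu-e^{-u}m_\theta)\alpha\big)\wedge\alpha^\perp .
\]
The kernel of $d\alpha_a$ is therefore spanned by
\[
F_a=X+(Hu-e^{-u}m_\theta)V .
\]
We denote the flow of $F_a$ by $\varphi^a_t$. Since $X=\eta_++\eta_-$ and $H=i(\eta_+-\eta_-)$, every $h\in\Omega_k$ satisfies
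\begin{equation}\label{eq-degrees}
F_ah\in\Omega_{k-1}\oplus\Omega_k\oplus\Omega_{k+1},\qquad
\Pi_{k+1}F_ah=e^{ku}\eta_+(e^{-ku}h).
\end{equation}

\subsection{Tame estimates}

For an integer $s\geq0$, we write $\|\cdot\|_s$ for the $C^s$ norm. For functions on $Y$, we define it using finitely many vector fields that span $TY$ and commute with $V$, namely $V$ and horizontal lifts of vector fields on $\Sph^2$. These fields commute with every $\Pi_k$. Thus $\|\Pi_kf\|_s\leq k^{-2}\|V^2f\|_s$ for $k\neq0$, and
\begin{equation}\label{eq-szego}
\|\Pi_+f\|_s+\|\Pi_{>N}f\|_s\leq C\|f\|_{s+2}.
\end{equation}
Norms of maps into $Y$ are defined by embedding $Y$ in a Euclidean space.

The following facts are standard; see \cite{Ham}, Part II. The first estimate in (T3) follows from the chain rule, (T1) and Gronwall's inequality.

\begin{itemize}
\item[(T1)] If $s=(1-t)p+tq$ with $0\leq t\leq1$, then $\|f\|_s\leq C\|f\|_p^{1-t}\|f\|_q^{t}$.
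\item[(T2)] We have $\|fh\|_s\leq C_s(\|f\|_s\|h\|_0+\|f\|_0\|h\|_s)$. If $G$ is a fixed smooth map and $f$ takes values in a fixed compact subset of its domain, then $\|G\circ f\|_s\leq C_s(1+\|f\|_s)$.
\item[(T3)] Let $Z$ range over a $C^1$-bounded set of vector fields, and let $\kappa:[-T,T]\times Y\to Y$ be its flow, with $T$ fixed. Then $\|\kappa\|_s\leq C_s(1+\|Z\|_s)$. For every function or one-form $\beta$ and $|t|\leq T$,
\[
\|\kappa_t^*\beta\|_s\leq C_s\big(\|\beta\|_s+\|\beta\|_1\|Z\|_{s+1}\big).
\]
\item[(T4)] On sections of a vector bundle over a closed manifold there are linear smoothing operators $S_\tau$, $\tau\geq1$, such that for $p\leq q$
\[
\|S_\tau f\|_q\leq C\tau^{q-p}\|f\|_p,\qquad \|f-S_\tau f\|_p\leq C\tau^{p-q}\|f\|_q .
\]
\end{itemize}
By averaging, we may assume that the smoothing operators on vector fields of $Y$ commute with $\iota_*$.

\begin{definition}
A family of linear operators $L_a$ is \emph{tame} if there are $d\in\mathbb N$ and $\delta>0$ such that $L_a$ is defined whenever $\|a\|_d\leq\delta$, and then
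\[
\|L_af\|_s\leq C_s\big(\|f\|_{s+d}+\|a\|_{s+d}\|f\|_d\big)\qquad\text{for all } s\geq0,
\]
with $C_s$ independent of $a$ and $f$.
\end{definition}

No regularity in $a$ is required. Sums and compositions of tame families are tame. The operators $G_k$, $\Pi_k$, $\Pi_+$ and $\Pi_{>N}$ are tame. By (T2), so is any differential operator whose coefficients are smooth functions of a finite jet of $a$, such as $F_a$.

\section{Coboundaries induced by conjugate points}\label{sec-linear}

This section is devoted to the following result and to its consequence for one-forms, Corollary \ref{cor-linear}.

\begin{thm}\label{thm-linear}
There is a tame family of operators $f\mapsto\psi$ on real functions on $Y$ such that
\[
f+F_a\psi\in\Omega_{-1}\oplus\Omega_0\oplus\Omega_1 .
\]
\end{thm}

\subsection{Bounded degrees}

\begin{lem}\label{lem-low}
For every $N\geq0$ there is a tame family $E^N_a$ such that
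\[
\Pi_+F_aE^N_af=\sum_{k=1}^N\Pi_kf\qquad\text{for all } f\in C^\infty(Y,\mathbb C).
\]
\end{lem}

\begin{proof}
Take $E^0_a=0$. For $N\geq1$, let
\[
h=e^{(N-1)u}\,G_{N-1}\big(e^{-(N-1)u}\,\Pi_Nf\big)\in\Omega_{N-1}.
\]
By \eqref{eq-degrees}, $F_ah$ has no component of degree larger than $N$, and $\Pi_NF_ah=\Pi_Nf$. So we can define $E^N_af=h+E^{N-1}_a(f-F_ah)$.
\end{proof}

\subsection{Waves}

We do not control the constants in Lemma \ref{lem-low} as $N\to\infty$. High degrees are treated by a different method, based on the next lemma.

\begin{lem}\label{lem-cover}
There exist
\begin{itemize}
\item a finite open cover $\{U_j\}$ of $Y$,
\item smooth maps $x_j:Y\to\R^3$ that are charts near $\overline{U_j}$ and satisfy $x_j(\overline{U_j})\subset(-\pi,\pi)^3$,
\item a finite non-empty set $\mathcal I$ of compact intervals of positive length,
\item constants $c,\delta_0\in(0,1)$,
\end{itemize}
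with the following property. For each $j$ and each $\xi\in\R^3\setminus\{0\}$ there is $I\in\mathcal I$ such that one of the two statements below holds for all $a$ with $\|a\|_2\leq\delta_0$:
\begin{itemize}
\item[$(i)$] $|F_a(\xi\cdot x_j)|\geq c|\xi|$ on $U_j$;
\item[$(ii)$] $V\big((\xi\cdot x_j)\circ\varphi^a_t\big)(y)\leq-c|\xi|$ whenever $t\in I$ and $\varphi^a_t(y)\in U_j$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\varphi_t=\varphi_t^0$ be the geodesic flow, and put $V_t=(\varphi_t)_*V$ and $H_t=(\varphi_t)_*H$. By \eqref{eq-structure},
\[
\partial_tV_t=H_t,\qquad \partial_tH_t=-(K\circ\varphi_{-t})V_t .
\]
Let $\zeta\in T_y^*Y$ be a non-zero covector with $\zeta(X)=0$. The function $J(t)=\zeta(V_t(y))$ solves the Jacobi equation along the geodesic $t\mapsto\pi\varphi_{-t}(y)$. Its initial data $(\zeta(V),\zeta(H))$ are not zero. By \eqref{star} and Sturm's separation theorem, $J$ vanishes somewhere. Its zeros are simple, so $J(t)<0$ for some $t$.

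By compactness, the bundle of rays in $T^*Y$ has a finite open cover $\{O_i\}$ with the following property. For each $i$, either $\zeta(X)\neq0$ on $\overline{O_i}$, or there is a compact interval $I_i$ of positive length such that $\zeta(V_t)<0$ on $\overline{O_i}$ for all $t\in I_i$. In the first case, put $I_i=[0,1]$. Let $\mathcal I=\{I_i\}$.

If $x$ is a chart near a point and $U$ is a sufficiently small neighbourhood of that point, then, for every $\xi\neq0$, the set of rays spanned by $d(\xi\cdot x)$ over $\overline U$ has diameter smaller than a Lebesgue number of the cover. So it lies in one of the sets $O_i$. Covering $Y$ by finitely many such neighbourhoods proves the lemma for $a=0$, because
\[
V\big((\xi\cdot x_j)\circ\varphi_t\big)(y)=d(\xi\cdot x_j)\big(V_t(\varphi_t y)\big).
\]
As $\|a\|_2\to0$, we have $F_a\to X$ in $C^1$, and $\varphi^a_t\to\varphi_t$ in $C^1$ uniformly for bounded $t$. The inequalities therefore persist, with a smaller $c$.
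\end{proof}

Choose real functions $\rho_j\in C_c^\infty(U_j)$ with $\sum\rho_j^2=1$. Expanding $\rho_jf$ in a Fourier series in the chart $x_j$, we obtain, for every smooth $f$,
\[
f=\sum_j\sum_{\xi\in\Z^3}c_{j,\xi}(f)\,w_{j,\xi},\qquad w_{j,\xi}=\rho_j\,e^{i\xi\cdot x_j}.
\]
Write $\jap\xi=1+|\xi|$. The coefficients satisfy
\begin{equation}\label{eq-coeff}
|c_{j,\xi}(f)|\leq C_s\jap\xi^{-s}\|f\|_s .
\end{equation}
They have the form $c_{j,\xi}(f)=(f,e_{j,\xi})_{L^2(Y)}$, with $\|e_{j,\xi}\|_1\leq C\jap\xi$. Since $\|\Pi_{>N}e_{j,\xi}\|_{L^2}\leq N^{-1}\|Ve_{j,\xi}\|_{L^2}$, every continuous $f$ satisfies
\begin{equation}\label{eq-coeff-high}
|c_{j,\xi}(\Pi_{>N}f)|\leq \frac{C}{N}\jap\xi\,\|f\|_0 ,
\end{equation}
with $C$ independent of $N\geq1$.

For each $I\in\mathcal I$, fix a smooth function $\chi_I$ supported in $I$ with integral one. Given $(j,\xi)$, let $I$ be the interval provided by Lemma \ref{lem-cover}, or any element of $\mathcal I$ if $\xi=0$. Define
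\[
h_{j,\xi}=\int\chi_I(t)\,w_{j,\xi}\circ\varphi^a_t\,dt,\qquad
\psi_{j,\xi}=-\int\chi_I(t)\int_0^tw_{j,\xi}\circ\varphi^a_{t'}\,dt'\,dt .
\]
Then
\begin{equation}\label{eq-wave}
w_{j,\xi}=F_a\psi_{j,\xi}+h_{j,\xi}.
\end{equation}
The function $h_{j,\xi}$ need not be small. The key estimate is that its part of positive degree is small, in every norm.

\begin{lem}\label{lem-key}
If $\|a\|_2\leq\delta_0$, then for all $j$, $\xi$ and $s$,
\[
\|\Pi_+h_{j,\xi}\|_s\leq C_s\jap\xi^{-5}\big(1+\|a\|_{s+9}\big).
\]
\end{lem}

\begin{proof}
For $\xi=0$, this follows from \eqref{eq-szego} and (T3). Let $\lambda=|\xi|\geq1$. On $I\times Y$, write
\[
\chi_I(t)\,w_{j,\xi}(\varphi^a_ty)=b\,e^{i\lambda\Phi},\qquad
b=\chi_I\cdot(\rho_j\circ\varphi^a),\qquad \Phi=\lambda^{-1}(\xi\cdot x_j)\circ\varphi^a .
\]
We will integrate by parts, keeping track of the derivatives of $a$ as follows. Put
\[
n=s+7,\qquad \Gamma=\big(1+\|a\|_{n+2}\big)^{1/n}.
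\]
By (T3), $\|\varphi^a\|_1\leq C$ and $\|\varphi^a\|_{n+1}\leq C_s\Gamma^n$. By (T1), it follows that $\|\varphi^a\|_{i+1}\leq C_s\Gamma^i$ for $0\leq i\leq n$.

Say that a function defined near $\operatorname{supp}b$ has \emph{weight} $p$, where $0\leq p\leq n$, if its derivatives of order $i$ are bounded by $C_s\Gamma^{p+i}$ on $\operatorname{supp}b$, for $0\leq i\leq n-p$. Then $b$ and the first derivatives of $\Phi$ have weight zero. As long as they do not exceed $n$, weights add under multiplication and increase by one under differentiation. If a function of weight zero is uniformly bounded away from zero on $\operatorname{supp}b$, its reciprocal has weight zero.

Let $\mathcal D$ be a product of $r\leq s+2$ of the vector fields that define the norms on $Y$. By induction on $r$,
\begin{equation}\label{eq-expand}
\mathcal D\big(be^{i\lambda\Phi}\big)=\sum_{l=0}^r\lambda^l\,b_l\,e^{i\lambda\Phi},
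\end{equation}
where $b_l$ has weight $r-l$ and is supported in $\operatorname{supp}b$.

Suppose that alternative $(i)$ of Lemma \ref{lem-cover} holds. Then $|\partial_t\Phi|\geq c$ on $\operatorname{supp}b$. For every $q$ supported there,
\[
\int q\,e^{i\lambda\Phi}\,dt=\frac i\lambda\int\partial_t\Big(\frac q{\partial_t\Phi}\Big)e^{i\lambda\Phi}\,dt .
\]
Apply this identity $l+5$ times to the $l$-th term of \eqref{eq-expand}. We obtain $\lambda^{-5}$ times an amplitude of weight $r+5\leq n$. Hence $\|h_{j,\xi}\|_{s+2}\leq C_s\lambda^{-5}\Gamma^n$, and the lemma follows from \eqref{eq-szego}.

Suppose that alternative $(ii)$ holds, and let $r\leq s$ and $k\geq1$. The function
\[
\sigma=\frac{\lambda\,V\Phi-k}{\lambda+k}
\]
has weight zero, uniformly in $k$ and $\lambda$, and $\sigma\leq-c$ on $\operatorname{supp}b$. This is where the sign in $(ii)$ is used. Since $\Pi_k\circ(V-ik)=0$, every $q$ supported in $\operatorname{supp}b$ satisfies
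\[
\Pi_k\big(q\,e^{i\lambda\Phi}\big)=\frac i{\lambda+k}\,\Pi_k\Big(V\Big(\frac q\sigma\Big)e^{i\lambda\Phi}\Big).
\]
Apply this identity $l+7$ times to the $l$-th term of \eqref{eq-expand}. The resulting amplitude has weight $r+7\leq n$. As $\m!athcal D$ commutes with $\Pi_k$, integration in $t$ gives
\[
\|\Pi_kh_{j,\xi}\|_s\leq C_s\Gamma^n(\lambda+k)^{-7}\leq C_s\Gamma^n\lambda^{-5}k^{-2}.
\]
Summing over $k\geq1$ completes the proof.
\end{proof}

\subsection{The linearized equation}

\begin{proof}[Proof of Theorem \ref{thm-linear}]
Assume $\|a\|_9\leq\delta_0$. For smooth $f$, define
\[
A_af=\sum_{j,\xi}c_{j,\xi}(f)\,\psi_{j,\xi}.
\]
By (T3), $\|\psi_{j,\xi}\|_s\leq C_s(\jap\xi^s+\jap\xi\|a\|_{s+2})$. By \eqref{eq-coeff}, the series converges in $C^\infty$, and
\[
\|A_af\|_s\leq C_s\big(\|f\|_{s+4}+\|a\|_{s+2}\|f\|_5\big).
\]
So $A_a$ is tame. For continuous $f$, define
\[
R_af=\sum_{j,\xi}c_{j,\xi}(\Pi_{>N}f)\,\Pi_+h_{j,\xi}.
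\]
Since $\sum_{\xi\in\Z^3}\jap\xi^{-4}<\infty$, Lemma \ref{lem-key} and \eqref{eq-coeff-high} show that $R_af$ is smooth and
\begin{equation}\label{eq-remainder}
\|R_af\|_s\leq\frac{C_s}N\big(1+\|a\|_{s+9}\big)\|f\|_0 ,
\end{equation}
with $C_s$ independent of $N$. Notice that $\Pi_+R_a=R_a$. If $f$ is smooth, then \eqref{eq-wave} gives
\begin{equation}\label{eq-parametrix}
\Pi_{>N}f=\Pi_+F_aA_a\Pi_{>N}f+R_af .
\end{equation}

Fix $N$, independently of $a$, so large that $\|R_af\|_0\leq\frac12\|f\|_0$. Given a smooth $f$, there is a unique continuous $\tilde f$ with $\tilde f=f+R_a\tilde f$, and $\|\tilde f\|_0\leq2\|f\|_0$. By \eqref{eq-remainder}, $\tilde f$ is smooth and the family $f\mapsto\tilde f$ is tame. Put
\[
\psi'=E^N_a\tilde f+A_a\Pi_{>N}\tilde f .
\]
By Lemma \ref{lem-low} and \eqref{eq-parametrix},
\[
\Pi_+F_a\psi'=\Pi_+\tilde f-R_a\tilde f=\Pi_+f .
\]

Let $\psi_+=\Pi_+\psi'$. By \eqref{eq-degrees}, $F_a$ changes degrees by at most one. Therefore $\Pi_kF_a\psi_+=\Pi_kf$ for $k\geq2$, and $\Pi_kF_a\psi_+=0$ for $k\leq-1$. Now let $f$ be real. Complex conjugation commutes with $F_a$ and exchanges $\Omega_k$ with $\Omega_{-k}$. Hence $\psi=-\psi_+-\overline{\psi_+}$ satisfies $\Pi_k(f+F_a\psi)=0$ for all $|k|\geq2$. The map $f\mapsto\psi$ is built from tame families, so it is tame.
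\end{proof}

\begin{cor}\label{cor-linear}
There are $d\geq2$ and $\delta\in(0,1)$ with the following property. If $a=(u,\theta)$ satisfies $\|a\|_d\leq\delta$, then for every real one-form $\mu$ on $Y$ there are a function $v$ and a one-form $\vartheta$ on $\Sph^2$, and a vector field $Z$ on $Y$, such that
\begin{equation}\label{eq-linearized}
\mu+\Lie_Z\alpha_a=v\,e^u\alpha+\pi^*\vartheta
\end{equation}
and, for all $s\geq0$,
\begin{equation}\label{eq-tame}
\|(v,\vartheta,Z)\|_s\leq C_s\big(\|\mu\|_{s+d}+\|a\|_{s+d}\|\mu\|_d\big).
\end{equation}
If $\theta=0$ and $\mu$ is reversible, one can take $\vartheta=0$ and $Z$ invariant under $\iota$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm-linear} to $f=\mu(F_a)$. The conclusion can be written as
\[
\big(\mu(F_a)+F_a\psi\big)(y)=(v\,e^u)(\pi y)+\vartheta(y),
\]
which defines $v$ and $\vartheta$. Since $\alpha(F_a)=1$ and $d\pi(F_a(y))=y$, the one-form
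\[
\nu=v\,e^u\alpha+\pi^*\vartheta-\mu-d\psi
\]
vanishes on the kernel of $d\alpha_a$. As $\alpha_a$ is a contact form, there is a unique $Z$ with $\alpha_a(Z)=\psi$ and $i_Zd\alpha_a=\nu$. Cartan's formula gives \eqref{eq-linearized}. The field $Z$ depends linearly on $(\psi,\nu)$, with coefficients that are smooth functions of the one-jet of $a$. So the family $\mu\mapsto(v,\vartheta,Z)$ is tame, which is \eqref{eq-tame}.

If $\theta=0$ and $\iota^*\mu=-\mu$, then applying $-\iota^*$ to \eqref{eq-linearized} shows that $(v,-\vartheta,\iota_*Z)$ is another solution. Take the average of the two.
\end{proof}

\section{Metrics with prescribed geodesic flow}\label{sec-newton}

We pass from Corollary \ref{cor-linear} to the nonlinear problem by the Newton scheme with smoothing of Nash and Moser. We include the details, since the scheme works by composing diffeomorphisms and needs no regularity of the linear solution in $a$.

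\begin{proof}[Proof of Theorem \ref{thmA}]
Let $d$ and $\delta$ be as in Corollary \ref{cor-linear}. Put $\ell=d+2$ and $r=20\ell$. Assume $0<\|\beta-\alpha\|_r<\varepsilon$, and define
\[
\tau_0=\|\beta-\alpha\|_0^{-1/(10\ell)},\qquad \tau_{n+1}=\tau_n^{3/2}.
\]
By taking $\varepsilon$ small, we may assume that $\tau_0\geq2$ is larger than any given constant. The constants below do not depend on $\beta$ or $n$.

Starting from $\beta_0=\beta$ and $a_0=0$, we construct one-forms $\beta_n$ and pairs $a_n=(u_n,\theta_n)$. Write
\[
\mu_n=\beta_n-\alpha_{a_n},\qquad B_n(s)=1+\|a_n\|_s+\|\beta_n-\alpha\|_s .
\]
The induction hypothesis is
\begin{equation}\label{eq-induction}
\|a_n\|_\ell\leq\sum_{i<n}\tau_i^{-1},\qquad \|\mu_n\|_0\leq\tau_n^{-10\ell},\qquad B_n(20\ell)\leq\tau_n^{3\ell}.
\end{equation}
It holds for $n=0$, and it implies $\|a_n\|_\ell\leq\delta$ if $\tau_0$ is large.

\medskip
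\noindent\textbf{Step 1: the iteration.} Assume \eqref{eq-induction}. By (T2), $\|\mu_n\|_s\leq C_sB_n(s)$. Interpolating between the norms of order $0$ and $20\ell$, we get
\[
\|\mu_n\|_\ell\leq C\tau_n^{-10\ell\cdot\frac{19}{20}+3\ell\cdot\frac1{20}}\leq\tau_n^{-8\ell}.
\]
In particular, $\|\beta_n\|_2\leq C$. Let $\zeta_n$ be the triple given by Corollary \ref{cor-linear} for $a_n$ and $\mu_n$. By \eqref{eq-tame},
\begin{equation}\label{eq-zeta}
\|\zeta_n\|_2\leq C\tau_n^{-8\ell},\qquad \|\zeta_n\|_s\leq C_sB_n(s+d).
\end{equation}
Put $(v_n,\vartheta_n,Z_n)=S_{\tau_n}\zeta_n$. By (T4), this triple also satisfies \eqref{eq-zeta}. Let $\kappa_n$ be the time-one map of $Z_n$, and define
\[
\beta_{n+1}=\kappa_n^*\beta_n,\qquad a_{n+1}=a_n+(v_n,\vartheta_n).
\]

\medskip
\noindent\textbf{Step 2: the induction.} By (T4) and \eqref{eq-zeta},
\[
\|a_{n+1}-a_n\|_\ell\leq C\tau_n^{-7\ell}\leq\tau_n^{-1}.
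\]
This gives the first inequality of \eqref{eq-induction} for $n+1$.

For $s\geq\ell$, we have
\[
\|S_{\tau_n}\zeta_n\|_{s+1}\leq C_s\tau_n^{d+1}\|\zeta_n\|_{s-d}\leq C_s\tau_n^\ell B_n(s).
\]
Together with (T3), this yields
\begin{equation}\label{eq-high}
B_{n+1}(s)\leq C_s\tau_n^\ell B_n(s).
\end{equation}
So $B_{n+1}(20\ell)\leq C\tau_n^{4\ell}\leq\tau_{n+1}^{3\ell}$, which is the third inequality.

For the second one, write
\begin{align*}
\mu_{n+1}={}&\big(\kappa_n^*\beta_n-\beta_n-\Lie_{Z_n}\beta_n\big)+\Lie_{Z_n}\mu_n-(e^{v_n}-1-v_n)e^{u_n}\alpha\\
&+\big(\mu_n+\Lie_{Z_n}\alpha_{a_n}-v_ne^{u_n}\alpha-\pi^*\vartheta_n\big).
\end{align*}
By Taylor's formula, the $C^0$ norm of the first line is at most
\[
C\big(\|Z_n\|_2^2\|\beta_n\|_2+\|Z_n\|_1\|\mu_n\|_1+\|v_n\|_0^2\big)\leq C\tau_n^{-16\ell}.
\]
By \eqref{eq-linearized}, the second line would vanish if $S_{\tau_n}\zeta_n$ were replaced by $\zeta_n$. Its $C^0$ norm is therefore at most
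\[
C\|\zeta_n-S_{\tau_n}\zeta_n\|_1\leq C\tau_n^{1+d-20\ell}\|\zeta_n\|_{20\ell-d}\leq C\tau_n^{-19\ell}B_n(20\ell)\leq C\tau_n^{-16\ell}.
\]
Thus $\|\mu_{n+1}\|_0\leq\tau_n^{-15\ell}=\tau_{n+1}^{-10\ell}$, and \eqref{eq-induction} holds for all $n$.

\medskip
\noindent\textbf{Step 3: smooth convergence.} For every $s\geq\ell$, \eqref{eq-high} gives
\[
\tau_{n+1}^{-3\ell}B_{n+1}(s)\leq C_s\tau_n^{-\ell/2}\cdot\tau_n^{-3\ell}B_n(s).
\]
Since $\tau_n\geq2^{(3/2)^n}$, the factor $C_s\tau_n^{-\ell/2}$ is at most one except for a number of indices bounded in terms of $s$. Hence $B_n(s)\leq C_s\tau_n^{3\ell}B_0(s)$, with a new constant. By (T1) and \eqref{eq-zeta}, for every $s\geq1$,
\[
\|S_{\tau_n}\zeta_n\|_s\leq C_s\|\zeta_n\|_0^{1/2}\|\zeta_n\|_{2s}^{1/2}\leq C_s\tau_n^{-5\ell/2}B_0(2s+\ell)^{1/2}.
\]
Summing over $n$, we obtain
\begin{equation}\label{eq-sum}
\sum_n\|(v_n,\vartheta_n,Z_n)\|_s\leq C_s\|\beta-\alpha\|_0^{1/4}\big(1+\|\beta-\alpha\|_{2s+\ell}\big)^{1/2}.
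\end{equation}

It follows that $a_n$ converges in $C^\infty$ to a pair $a=(u,\theta)$. Let $\Psi_n=\kappa_0\circ\cdots\circ\kappa_{n-1}$, so that $\Psi_n^*\beta=\beta_n$. The inverse of $\Psi_n$ is the time-$n$ map of the time-dependent vector field that equals $-Z_i$ for $t\in[i,i+1)$. By \eqref{eq-sum}, each $C^s$ norm of this field is integrable over $[0,\infty)$. So $\Psi_n$ converges in $C^\infty$ to a diffeomorphism $\Psi$. Since $\|\mu_n\|_0\to0$, we conclude that $\Psi^*\beta=\alpha_a$. Estimate \eqref{eq-sum} also shows that $(a,\Psi)\to(0,\mathrm{id})$ in $C^\infty$ as $\beta\to\alpha$ in $C^\infty$.

Finally, suppose that $\beta$ is reversible, and use the last assertion of Corollary \ref{cor-linear} at each step. By induction, $\theta_n=0$, $\beta_n$ is reversible, and $\kappa_n$ commutes with $\iota$. So $\theta=0$ and $\Psi$ commutes with $\iota$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
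Katok \cite{Kat} proved that the round metric on $\Sph^2$ is a $C^\infty$-limit of non-reversible Finsler metrics whose geodesic flows are ergodic with respect to the Liouville measure. Pull their contact forms back to $Y$ by radial projection. The resulting forms converge to $\alpha$, and Theorem \ref{thmA} conjugates their Reeb flows to the geodesic flows of Randers metrics as in the statement. The Reeb flow of $\alpha_a$ and the corresponding magnetic flow are both time changes of $\varphi^a_t$. They have the same invariant sets, so one is ergodic if and only if the other is.
\end{proof}

\section{Spheres with positive metric entropy}\label{sec-entropy}

\subsection{Perturbations of Poincar\'e maps}

We first deduce from Theorem \ref{thmA} that all small perturbations of a Poincar\'e map are Riemannian.

Let $(\Sph^2,g)$ satisfy \eqref{star}, and let $\mathcal O\subset Y$ be a periodic orbit of the geodesic flow $\varphi_t$. Then $\iota(\mathcal O)\cap\mathcal O=\emptyset$, because $\varphi_t(y)=\iota(y)$ would make $\varphi_{t/2}(y)$ a fixed point of $\iota$. By Darboux's theorem, there is a box $W=[0,t_0]\times\D\subset Y$, with $\D\subset\R^2$ a disc centred at the origin, in which
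\[
\alpha=dt+\lambda_0,\qquad d\lambda_0=dz_1\wedge dz_2,\qquad \mathcal O\cap W=[0,t_0]\times\{0\}.
\]
Here $\lambda_0$ is a one-form on $\D$. We take $W$ so small that $\iota(W)$ is disjoint from $W\cup\mathcal O$.

Choose a smaller concentric disc $\D'$ on which the first return map $P:\D'\to\D$ to $\{0\}\times\D$ is defined. We may assume that the orbits starting on $\{0\}\times\D'$ avoid $W\cup\iota(W)$ from the time they leave $W$ until they return.

\begin{lem}\label{lem-plug}
Let $Q_m$ be area-preserving diffeomorphisms of $\D'$, supported in a fixed compact subset of its interior, with $Q_m\to\mathrm{id}$ in $C^\infty$. Then, for large $m$, there are metrics $g_m=e^{2u_m}g$, converging to $g$ in $C^\infty$, whose geodesic flows have a local section with return map $P\circ Q_m$. The Liouville measure induces a multiple of the area $d\lambda_0$ on this section.
\end{lem}

\begin{proof}
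For large $m$, $Q_m$ has a compactly supported generating function, which tends to zero in $C^\infty$. Scaling this function gives a Hamiltonian isotopy from the identity to $Q_m$. After reparametrizing time, $Q_m$ is the time-$t_0$ map of a vector field $\Xi^m_t$ with $i_{\Xi^m_t}d\lambda_0=d_z\mathcal H^m_t$. Here $\mathcal H^m$ is compactly supported in the interior of $[0,t_0]\times\D'$ and tends to zero in $C^\infty$.

Extend $\nu_m=\mathcal H^m\,dt$ by zero to $Y$, and put
\[
\beta_m=\alpha+\nu_m-\iota^*\nu_m .
\]
This form is reversible and converges to $\alpha$. In $W$, we have $d\beta_m=d\lambda_0+d_z\mathcal H^m\wedge dt$, whose kernel is spanned by $\partial_t+\Xi^m_t$. Outside $W\cup\iota(W)$, we have $\beta_m=\alpha$. So the Reeb flow of $\beta_m$ has return map $P\circ Q_m$ on $\{0\}\times\D'$, and $\beta_m\wedge d\beta_m$ induces $d\lambda_0$ there. Now apply Theorem \ref{thmA}.
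\end{proof}

\subsection{Proof of Theorem B}

We use the following case of the main theorem of Berger and Turaev.

\begin{thm}[See \cite{BT}, Theorem A]\label{thm-BT}
A smooth area-preserving diffeomorphism of the closed disc with an elliptic fixed point in the interior is a $C^\infty$-limit of smooth area-preserving diffeomorphisms of the disc that have positive entropy with respect to area.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\mathcal O$ be a non-hyperbolic periodic orbit, and let $P$ be as above, so that $|\operatorname{tr}dP(0)|\leq2$. We modify $P$ three times. Each modification is a composition on the right with an area-preserving diffeomorphism that is supported near the origin and can be taken arbitrarily $C^\infty$-close to the identity.

First, compose with a map that equals the rotation $R_\phi$ by a small angle $\phi$ near the origin. The function $\phi\mapsto\operatorname{tr}(dP(0)R_\phi)$ is a sinusoid of mean zero and amplitude at least $2$. So $\phi$ can be chosen arbitrarily small and such that the new map $P_1$ has an elliptic fixed point at the origin, with irrational rotation number.

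Second, apply the Birkhoff normal form and Borel's lemma. In suitable smooth area-preserving coordinates near the origin, $P_1=P_*\circ E$. Here $P_*$ rotates each circle centred at the origin, and $E$ is an area-preserving map that is tangent to the identity to infinite order at the origin. The generating function of $E^{-1}$ is flat at the origin. Cutting it off at a scale tending to zero gives maps that converge to the identity in $C^\infty$ and equal $E^{-1}$ near the origin. Composing with one of them, we obtain a map $P_2$ that equals $P_*$ on a closed round disc $\Delta$. In particular, $P_2(\Delta)=\Delta$.

Third, Theorem \ref{thm-BT} gives area-preserving diffeomorphisms $q_i$ of $\Delta$, converging to the identity in $C^\infty$, such that $P_2\circ q_i$ has positive entropy on $\Delta$. Using a continuous linear extension operator and a cutoff, extend them to diffeomorphisms $\tilde q_i\to\mathrm{id}$ supported in a slightly larger concentric disc $\Delta'$. The forms $\tilde q_i^*d\lambda_0-d\lambda_0$ tend to zero, have integral zero, and are supported in the annulus $\overline{\Delta'\setminus\Delta}$. Integration in polar coordinates gives primitives that tend to zero and are supported in the same annulus. By Moser's argument, we can correct $\tilde q_i$ in this annulus so that it preserves area and still converges to the identity.

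Choosing the three modifications successively, we obtain maps $Q_m$ as in Lemma \ref{lem-plug} such that $P\circ Q_m$ has an invariant disc on which its entropy is positive. Let $g_m$ be the metrics given by that lemma. The orbits through the invariant disc form an invariant set of positive Liouville measure. On it, the geodesic flow of $g_m$ is a suspension of $P\circ Q_m$ with a smooth positive roof function. By Abramov's formula \cite{Abr}, the metric entropy of $g_m$ is positive.

For the last assertion, we use a theorem of Contreras and Oliveira \cite{CO}: every Riemannian metric on $\Sph^2$ is a $C^2$-limit of smooth metrics that have an elliptic closed geodesic. Positive curvature is a $C^2$-open condition and implies \eqref{star}. So the first assertion applies to these approximations.
\end{proof}

\subsection{Higher dimensions}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $g$ be the round metric on $\Sph^2$. Theorem \ref{thmB} gives metrics $g_m=e^{2u_m}g\to g$ with positive metric entropy, which settles the case $n=2$.

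Let $n\geq3$, and view $\Sph^n$ in $\R^3\times\R^{n-2}$. Let $\varrho$ be the norm of the first component. The open set $\{\varrho>0\}$ is the product $B\times\Sph^2$, where $B$ is an open hemisphere of dimension $n-2$, and the round metric there is $g_B+\varrho^2g$. Choose a smooth function $\chi(\varrho)$ that equals $0$ for $\varrho\leq1/4$ and $1$ for $\varrho\geq1/2$. The metrics
\[
\hat g_m=g_B+\varrho^2e^{2\chi(\varrho)u_m}g
\]
extend smoothly to $\Sph^n$ and converge to the round metric in $C^\infty$.

On $\{\varrho>1/2\}$, $\hat g_m$ is the warped product $g_B+\varrho^2g_m$. Along a unit speed geodesic $(b(t),x(t))$ in this region, the quantity $J=\varrho^2|\dot x|_{g_m}$ is constant, and $J\leq\varrho$. Hence the unit vectors with $\varrho>1/2$ and $J>1/2$ form a non-empty open invariant set $\mathcal U$, and each orbit in $\mathcal U$ stays in a compact subset of it.

The set $\mathcal U$ is the product of an open subset of $TB$, with coordinates $(b,\dot b)$, and the unit tangent bundle of $g_m$, with coordinate $y=\dot x/|\dot x|_{g_m}$. The evolution of $(b,\dot b)$ does not depend on $y$. The vector $y$ follows the geodesic flow of $g_m$, and by time $t\geq0$ it has advanced by
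\[
\int_0^tJ\varrho^{-2}\,dt'\geq t/2 .
\]
Varying only the initial value of $y$, we see that a vector in $\mathcal U$ has a positive Lyapunov exponent whenever its component $y$ has one. By Pesin's formula for $g_m$ and Fubini's theorem, this happens on a set of positive measure. By Pesin's formula for $\hat g_m$, the metric entropy of $\hat g_m$ is positive.
\end{proof}

\section{A rigidity result for Zoll spheres}\label{sec-zoll}

We use two known results. On a positively curved sphere, $w_B$ is the least length of a closed geodesic, and the closed geodesics of that length are simple \cite{CC}. Every Zoll metric on $\Sph^2$ is a local maximum, in the $C^\infty$ topology, of the ratio between the square of the least length of a closed geodesic and the area \cite{ABHS2}.

\begin{proof}[Proof of Theorem \ref{thmE}]
Positive curvature is an open condition, so these two results show that a positively curved Zoll metric is a local maximum of $w_B^2/\mathrm{area}$.

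For the converse, we follow the idea of \cite{APB}. Let $g$ be positively curved and not Zoll, and put $L=w_B(\Sph^2,g)$. The set
\[
\Lambda=\{y\in Y:\varphi_L(y)=y\}
\]
is closed and invariant under $\iota$. If it were all of $Y$, every geodesic would be a shortest closed geodesic, and $g$ would be Zoll. So there is an $\iota$-invariant function $f\geq0$, not identically zero, that vanishes in a neighbourhood $U$ of $\Lambda$. For small $t>0$, the form $\beta_t=(1-tf)\alpha$ is a reversible contact form, and its contact volume is smaller than that of $\alpha$.

We claim that the least period of the Reeb flow of $\beta_t$ equals $L$ when $t$ is small. The orbits in $\Lambda$ are still orbits of period $L$. Suppose that there were $t_i\to0$ and periodic orbits of $\beta_{t_i}$ of period less than $L$. The Reeb fields converge to the non-vanishing field $X$, so these periods are bounded away from zero. A subsequence converges to a periodic orbit of $X$ of period at most $L$, which must lie in $\Lambda$. For large $i$, the orbits then lie in $U$, where $\beta_{t_i}=\alpha$. They are closed geodesics of $g$ shorter than $L$, a contradiction.

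By Theorem \ref{thmA}, there are metrics $g_t\to g$ whose Liouville forms are pull-backs of $\beta_t$ by diffeomorphisms. For small $t$, they are positively curved, and so $w_B(\Sph^2,g_t)=L$. The contact volume of a unit tangent bundle is $2\pi$ times the area of the surface. Hence $\mathrm{area}(\Sph^2,g_t)<\mathrm{area}(\Sph^2,g)$, and $g$ is not a local maximum.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABHS1} A. Abbondandolo, B. Bramham, U. L. Hryniewicz and P. A. S. Salom\~ao, \emph{A systolic inequality for geodesic flows on the two-sphere}, Math. Ann. 367 (2017), 701--753.

\bibitem{ABHS2} A. Abbondandolo, B. Bramham, U. L. Hryniewicz and P. A. S. Salom\~ao, \emph{Sharp systolic inequalities for Reeb flows on the three-sphere}, Invent. Math. 211 (2018), 687--778.

\bibitem{Abr} L. M. Abramov, \emph{On the entropy of a flow}, Dokl. Akad. Nauk SSSR 128 (1959), 873--875.

\bibitem{APB} J. C. \'Alvarez Paiva and F. Balacheff, \emph{Contact geometry and isosystolic inequalities}, Geom. Funct. Anal. 24 (2014), 648--669.

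\bibitem{AMN} L. Ambrozio, F. C. Marques and A. Neves, \emph{Riemannian metrics on the sphere with Zoll families of minimal hypersurfaces}, J. Differential Geom. (2025).

\bibitem{AMM} L. Ambrozio, I. Miranda and R. Montezuma, \emph{Ambient geometry via min-max widths of embedded circles}, arXiv:2607.12979.

\bibitem{BT} P. Berger and D. Turaev, \emph{On Herman's positive entropy conjecture}, Adv. Math. 349 (2019), 1234--1288.

\bibitem{BLP} J. Bohr, T. Lefeuvre and G. P. Paternain, \emph{Invariant distributions and the transport twistor space of closed surfaces}, J. Lond. Math. Soc. 109 (2024).

\bibitem{BCI} D. Burago, D. Chen and S. Ivanov, \emph{Flexibility of sections of nearly integrable Hamiltonian systems}, preprint (2020).

\bibitem{BI} D. Burago and S. Ivanov, \emph{Boundary distance, lens maps and entropy of geodesic flows of Finsler metrics}, Geom. Topol. 20 (2016), 469--490.

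\bibitem{BGR} K. Burns, T. Gedeon and Y. Ruan, \emph{A smooth Riemannian metric on an arbitrary product of spheres with Bernoulli geodesic flow}, arXiv:2610.30464.

\bibitem{BG} K. Burns and M. Gerber, \emph{Real analytic Bernoulli geodesic flows on $S^2$}, Ergodic Theory Dynam. Systems 9 (1989), 27--45.

\bibitem{BM} K. Burns and V. S. Matveev, \emph{Open problems and questions about geodesics}, Ergodic Theory Dynam. Systems 41 (2021), 641--684.

\bibitem{CC} E. Calabi and J. Cao, \emph{Simple closed geodesics on convex surfaces}, J. Differential Geom. 36 (1992), 517--549.

\bibitem{CO} G. Contreras and F. Oliveira, \emph{$C^2$ densely the 2-sphere has an elliptic closed geodesic}, Ergodic Theory Dynam. Systems 24 (2004), 1395--1423.

\bibitem{CP} G. Contreras and G. P. Paternain, \emph{Genericity of geodesic flows with positive topological entropy on $S^2$}, J. Differential Geom. 61 (2002), 1--49.

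\bibitem{CG} D. Cristofaro-Gardiner, \emph{Low-dimensional topology and symplectic dynamics}, arXiv:2510.07680.

\bibitem{Don} V. J. Donnay, \emph{Geodesic flow on the two-sphere, Part I: Positive measure entropy}, Ergodic Theory Dynam. Systems 8 (1988), 531--553.

\bibitem{Gui} V. Guillemin, \emph{The Radon transform on Zoll surfaces}, Adv. Math. 22 (1976), 85--119.

\bibitem{GK} V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980), 301--312.

\bibitem{Ham} R. S. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982), 65--222.

\bibitem{Kat} A. B. Katok, \emph{Ergodic perturbations of degenerate integrable Hamiltonian systems}, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973), 539--576.

\bibitem{KT} W. Klingenberg and F. Takens, \emph{Generic properties of geodesic flows}, Math. Ann. 197 (1972), 323--334.

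\bibitem{KW} G. Knieper and H. Weiss, \emph{A surface with positive curvature and positive topological entropy}, J. Differential Geom. 39 (1994), 229--249.

\bibitem{MSU} F. Monard, P. Stefanov and G. Uhlmann, \emph{The geodesic ray transform on Riemannian surfaces with conjugate points}, Comm. Math. Phys. 337 (2015), 1491--1513.

\bibitem{Nir} L. Nirenberg, \emph{The Weyl and Minkowski problems in differential geometry in the large}, Comm. Pure Appl. Math. 6 (1953), 337--394.

\bibitem{PSU} G. P. Paternain, M. Salo and G. Uhlmann, \emph{Geometric Inverse Problems, with Emphasis on Two Dimensions}, Cambridge University Press, 2023.

\bibitem{Pes} Ya. B. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977), no. 4, 55--114.

\bibitem{Rif} L. Rifford, \emph{Closing geodesics in $C^1$ topology}, J. Differential Geom. 91 (2012), 361--381.

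\end{thebibliography}

\end{document}
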